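\documentclass[a4paper,12pt,reqno]{amsart}

\usepackage[T1]{fontenc}
\usepackage[left=2.5cm,right=2.5cm,top=3.5cm,bottom=3.5cm]{geometry}
\usepackage{amsmath,amssymb,mathrsfs,enumerate}
\usepackage{hyperref}

\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\newcommand{\R}{\mathbb{R}}
\newcommand{\eps}{\varepsilon}
\newcommand{\de}{\partial}
\newcommand{\D}{\mathsf{D}}
\newcommand{\X}{\mathsf{X}}
\newcommand{\A}{\mathcal{A}}
\newcommand{\Cyl}{\mathcal{C}}
\newcommand{\exc}{\mathbf{e}}
\newcommand{\redb}{\mathscr{F}}
\newcommand{\Haus}[1]{\mathscr{H}^{#1}}
\newcommand{\Leb}[1]{\mathscr{L}^{#1}}
\newcommand{\loc}{\mathrm{loc}}
\renewcommand{\div}{\operatorname{div}}
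\DeclareMathOperator{\Lip}{Lip}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\Reg}{Reg}
\DeclareMathOperator{\Sing}{Sing}
\allowdisplaybreaks

\begin{document}

\title[Distributional fractional minimal surfaces]{A distributional approach to fractional minimal surfaces: regularity of minimisers}
\author{Claude}
\date{Autonomous unpublished manuscript}


\begin{abstract}
We develop a regularity theory for minimisers and almost minimisers of the fractional Caccioppoli $\alpha$-perimeter $|D^\alpha\chi_E|$ of Comi and Stefani. For every $\alpha\in(0,1)$ we prove the counterpart of De Giorgi's Regularity Theorem: a point of $\de E$ belongs to the fractional reduced boundary if and only if $\de E$ is a $C^{1,\gamma}$ hypersurface around it. The estimates are uniform as $\alpha\to1^-$. We deduce that, for $\alpha$ close to~$1$, minimisers have no singularities and entire minimisers are flat in dimension $n\le7$, while for $n\ge8$ the singular set has dimension at most $n-8+o(1)$. No comparison principle and no monotonicity formula are available for this functional, and our proof is purely variational.
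\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

\subsection{The distributional fractional perimeter}

For $\alpha\in(0,1)$, the Riesz \emph{fractional gradient} of a function $f$ on $\R^n$ is
\begin{equation}\label{eq:nabla}
\nabla^\alpha f(x):=\mu_{n,\alpha}\int_{\R^n}\frac{(y-x)(f(y)-f(x))}{|y-x|^{n+\alpha+1}}\,dy,
\qquad
\mu_{n,\alpha}:=2^\alpha\pi^{-\frac n2}\frac{\Gamma(\frac{n+\alpha+1}2)}{\Gamma(\frac{1-\alpha}2)},
\end{equation}
and the fractional divergence $\div^\alpha$ is minus its adjoint, see~\cite{SS15,S20}. Comi and Stefani~\cite{CS19} used this duality to transfer De Giorgi's notion of perimeter to the fractional setting. The \emph{fractional Caccioppoli $\alpha$-perimeter} of a set $E$ in an open set~$A$ is
\begin{equation}\label{eq:perimeter}
|D^\alpha\chi_E|(A):=\sup\Big\{\int_E\div^\alpha\varphi\,dx:\varphi\in C^\infty_c(A;\R^n),\ |\varphi|\le1\Big\}.
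\end{equation}
When it is locally finite, $D^\alpha\chi_E$ is a vector valued Radon measure. The \emph{fractional reduced boundary} $\redb^\alpha E$ then consists of the points $x$ of its support at which
\[
\nu^\alpha_E(x):=\lim_{r\to0}\frac{D^\alpha\chi_E(B_r(x))}{|D^\alpha\chi_E|(B_r(x))}
\]
exists and is a unit vector. The main theorem of~\cite{CS19} is that blow-ups exist at these points. Their shape was studied further in~\cite{CS24}, and the limit $\alpha\to1^-$ in~\cite{CS23}. For variational problems involving the fractional variation we refer to~\cite{ADJS22,FPSS22,Sch22}.

The open problems listed in~\cite[Section~1.4]{CS19} include the uniqueness of blow-ups, a structure theorem for $\redb^\alpha E$, and the use of~\eqref{eq:perimeter} in the study of fractional minimal surfaces. To our knowledge, the literature contains no regularity result for the sets which minimise~\eqref{eq:perimeter}, not even a density estimate.

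\subsection{Regularity of classical and non-local minimal surfaces}

In the classical theory, blow-ups are the first step towards De Giorgi's Regularity Theorem~\cite{DG61}: the reduced boundary of a perimeter minimiser is a smooth hypersurface. By the work of Simons and Federer, the rest of the boundary is empty for $n\le7$ and has dimension at most $n-8$ otherwise, see~\cite{G84,M12}. De Giorgi's scheme also applies to certain non-local perturbations of the perimeter~\cite{GMP22}.

For the standard fractional perimeter $P_\alpha(E)=[\chi_E]_{W^{\alpha,1}(\R^n)}$, the corresponding theory is due to Caffarelli, Roquejoffre and Savin~\cite{CRS10}. Caffarelli and Valdinoci~\cite{CV11,CV13} made it uniform as $\alpha\to1^-$, and so recovered the classical critical dimension for $\alpha$ close to~$1$. Planar minimisers are regular for every~$\alpha$ by~\cite{SV13}, and almost minimisers are treated in~\cite{CG10,DSVV26}. All of this rests on the positivity of the interaction defining~$P_\alpha$. Positivity gives a comparison principle, hence an Euler--Lagrange equation in the viscosity sense and a Harnack inequality. Moreover $P_\alpha$ is a quadratic energy, and this gives a monotonicity formula.

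These tools are not available for~\eqref{eq:perimeter}. The kernel in~\eqref{eq:nabla} is odd and vector valued, and the modulus is taken \emph{after} the integration, so that different parts of the set may cancel each other. The coarea formula fails~\cite[Corollary~5.6]{CS19}. The measure $|D^\alpha\chi_E|$ is not even carried by~$\de E$, as the example of a half-space shows.

\subsection{A regularity theory in the distributional setting}

Let $n\ge2$, let $\Omega\subset A$ be open sets and let $\Lambda\ge0$. We call $E$ a \emph{$\Lambda$-minimiser} in $\Omega$ if
\[
\big(|D^\alpha\chi_E|-|D^\alpha\chi_F|\big)(A)\le\Lambda\,|E\triangle F|
\qquad\text{whenever }E\triangle F\Subset\Omega,
\]
see Definition~\ref{def:min}. Both natural choices $A=\Omega$ and $A=\R^n$ are allowed. The class contains the solutions of Plateau's problem, which exist by Proposition~\ref{prop:existence}, as well as isoperimetric and Cheeger sets. For \emph{every} $\alpha\in(0,1)$ we prove the following facts about a $\Lambda$-minimiser~$E$:
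\begin{itemize}
\item $E$ and its complement satisfy uniform density estimates (Theorem~\ref{thm:density});
\item if in some small ball centred on $\de E$ the set $E$ is close in measure to a half-space, or has small excess, then $\de E$ is a $C^{1,\gamma}$ graph in a smaller ball, for $\gamma<\alpha/2$ and with constants which stay bounded as $\alpha\to1^-$ (Theorem~\ref{thm:eps});
\item De Giorgi's Regularity Theorem holds: inside $\Omega$, the set $\redb^\alpha E\cap\de E$ is exactly the regular part of $\de E$, it is a $C^{1,\gamma}$ hypersurface with inner normal~$\nu^\alpha_E$, and at each of its points the blow-up is a unique half-space (Theorem~\ref{thm:DG}).
\end{itemize}
For $\alpha$ close to $1$ we also control the singular set (Theorem~\ref{thm:sing}):
\begin{itemize}
\item if $n\le7$, then $\Lambda$-minimisers have no singular points, and the only non-trivial entire minimisers are half-spaces;
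\item if $n\ge8$, then the singular set has Hausdorff dimension at most $n-8+o(1)$ as $\alpha\to1^-$.
\end{itemize}
These are the counterparts for~\eqref{eq:perimeter} of the regularity theorems of~\cite{CRS10} and~\cite{CV13}.

We follow De Giorgi's sequence of Lipschitz approximation, harmonic approximation and decay of the excess, as in~\cite[Part~III]{M12}. From~\cite{CRS10} we take the idea of assuming flatness at all larger scales and concluding by a Liouville theorem, and from~\cite{CV13} the strategy for $\alpha$ close to~$1$. Three further points make the scheme work here.

First, the divergence of $\nabla^\alpha\chi_E$ has a sign in each of the two phases. Together with the density estimates, this shows that the cancellations in~\eqref{eq:nabla} cost only a constant factor on average. Second, the part of $\de E$ missed by the Lipschitz approximation is not known to have small, or even finite, area. However, it has small $(n-\alpha)$-dimensional content, and this is enough to make it a quadratic error in~$W^{\alpha,1}$. Third, near a flat boundary $|\nabla^\alpha\chi_E|$ is bounded from below outside a small set. The smoothness of the Euclidean norm away from the origin then decouples this error from the graph, whose energy linearises to that of $(-\Delta)^{\frac{1+\alpha}2}$ on~$\R^{n-1}$.

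\subsection{Future developments}

The following questions are not settled here:
\begin{itemize}
\item the size of the singular set when $\alpha$ is not close to $1$. In this range we only show that $\Haus{n-\alpha}(\de E\cap\Omega)=0$, and that $\Haus{n-1}$-almost every boundary point is regular \emph{if} $E$ has locally finite perimeter. We do not exclude singular or even fractal minimisers for small~$\alpha$;
\item the removal of the error $o(1)$ in the dimension bound for $n\ge8$;
\item the optimal exponent $\gamma$, and higher regularity when $\Lambda=0$.
\end{itemize}

\subsection{Organisation of the paper}

Section~\ref{sec:prelim} collects notation and two preliminary lemmas. Section~\ref{sec:min} deals with existence, density estimates and compactness. In Section~\ref{sec:lip} we approximate minimisers by Lipschitz epigraphs, whose energy is linearised in Section~\ref{sec:graphs}. Section~\ref{sec:decay} proves the decay of the excess, and Section~\ref{sec:reg} the regularity theorems.

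\section{Preliminaries}\label{sec:prelim}

\subsection{General notation}

We fix $n\ge2$, $\alpha_0\in(0,1)$ and $\gamma\in(0,\alpha_0/2)$, and we let $\alpha\in[\alpha_0,1)$. Unless otherwise stated, constants depend only on $n,\alpha_0,\gamma$, and \emph{not on~$\alpha$}. We write $\mu:=\mu_{n,\alpha}$ and note that
\[
c(1-\alpha)\le\mu\le C(1-\alpha).
\]
Points of $\R^n$ are written as $x=(x',x_n)$. We let $B'_r$ be the ball of radius $r$ about the origin of $\R^{n-1}$, and we set $\Cyl_r:=B'_r\times(-r,r)$, $H_\nu:=\{x\cdot\nu>0\}$ and $H:=H_{e_n}$. Every measurable set $E$ is modified on a null set, as in~\cite[Proposition~12.19]{M12}, so that
\[
\de E=\{x:0<|E\cap B_r(x)|<|B_r|\text{ for all }r>0\}.
\]

For $f\in L^\infty(\R^n)$, the distribution $D^\alpha f$ acts by $\varphi\mapsto-\int f\div^\alpha\varphi\,dx$. The space $BV^\alpha(\R^n)$ consists of the $f\in L^1(\R^n)$ for which $D^\alpha f$ is a finite measure. We set
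\[
K(h):=\frac{\mu\,h}{|h|^{n+\alpha+1}},\qquad
\D f(x):=\mu\int_{\R^n}\frac{|f(y)-f(x)|}{|y-x|^{n+\alpha}}\,dy,\qquad
V_E:=\nabla^\alpha\chi_E .
\]
If $\D f\in L^1_\loc(U)$, then $D^\alpha f=\nabla^\alpha f\,\Leb n$ in $U$ and $|\nabla^\alpha f|\le\D f$, by the computation in~\cite[Proposition~4.8]{CS19}. In particular, if $f$ vanishes outside a compact set~$S$, then $D^\alpha f$ is a function outside $S$, and
\begin{equation}\label{eq:far}
\int_{\{\dist(\cdot,S)\ge r\}}|\nabla^\alpha f|\,dx\le Cr^{-\alpha}\|f\|_{L^1}.
\end{equation}
For every set $E$ we have $\D\chi_E\le C\mu\dist(\cdot,\de E)^{-\alpha}$. For a ball this gives
\begin{equation}\label{eq:ball}
\D\chi_{B_s}(y)\le C\mu\,\big||y|-s\big|^{-\alpha},\qquad
\D\chi_{B_s}(y)\le C\mu\,s^n|y|^{-n-\alpha}\ \text{ if }|y|\ge2s,
\end{equation}
so that $\int\D\chi_{B_s}\,dy\le Cs^{n-\alpha}$. Finally, we define the \emph{tail} of a set $S$ as
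\[
T(S,x,\rho):=\rho^\alpha\int_S\max\{\rho,|y-x|\}^{-n-\alpha}\,dy.
\]
By~\eqref{eq:ball} and the bound $\mu\le C(1-\alpha)$,
\begin{equation}\label{eq:average}
\frac1\rho\int_\rho^{2\rho}\Big(\int_S\D\chi_{B_s(x)}\,dy+\rho^{-\alpha}|S\cap B_s(x)|\Big)ds\le C\rho^{n-\alpha}\,T(S,x,\rho).
\end{equation}
Splitting the integral at $|y-x|=r$, we also get
\begin{equation}\label{eq:tail}
T(S,x,r/M)\le M^nr^{-n}|S\cap B_r(x)|+CM^{-\alpha_0}\qquad\text{for }M\ge1.
\end{equation}

\subsection{Intersection with a ball}

The next lemma is a local version of the Leibniz rules in~\cite[Theorem~5.2]{CS19} and~\cite[Theorem~1.1]{CS24}.

\begin{lemma}[Intersection with a ball]\label{lem:cut}
Let $f\in L^\infty(\R^n)$ be such that $D^\alpha f$ is a Radon measure in an open set $A$, and let $B\Subset A$ be an open ball. Then $\chi_Bf\in BV^\alpha(\R^n)$ and
\[
D^\alpha(\chi_Bf)=\chi_BD^\alpha f+Z\,\Leb n,\qquad\|Z\|_{L^1}\le\int|f|\,\D\chi_B\,dy.
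\]
Moreover, $|D^\alpha f(B)|\le\int|f|\,\D\chi_B\,dy$.
\end{lemma}

\begin{proof}
For $\zeta\in C^\infty_c(B)$ and $\varphi\in C^\infty_c(\R^n;\R^n)$ we have
\[
\div^\alpha(\zeta\varphi)(y)-\zeta(y)\div^\alpha\varphi(y)=\int K(y-x)\cdot\varphi(x)\,(\zeta(y)-\zeta(x))\,dx.
\]
Integrating against $f(y)\,dy$, we get $D^\alpha(\zeta f)=\zeta D^\alpha f+Z_\zeta\,\Leb n$, where
\[
Z_\zeta(x):=\int K(y-x)(\zeta(y)-\zeta(x))f(y)\,dy.
\]
Now let $\zeta$ run through mollifications of smaller concentric balls, converging to $\chi_B$ at every point. These functions are bounded in $BV$ and converge in $L^1$, hence in $W^{\alpha,1}$. So $Z_\zeta\to Z:=Z_{\chi_B}$ in $L^1$, and the first claim follows.

For $u\in BV^\alpha(\R^n)$ we have $D^\alpha u(\R^n)=0$, as one sees by testing with $\varphi(\cdot/R)$ and letting $R\to+\infty$. Taking $u=\chi_Bf$ gives the second claim.
\end{proof}

\subsection{A uniform isoperimetric inequality}

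We need versions of~\cite[Corollary~3.15 and Theorem~4.4]{CS19} whose constants stay bounded as $\alpha\to1^-$. Let $\beta_s=s^{-n}\beta(\cdot/s)$ be standard radial mollifiers.

\begin{lemma}[Uniform estimates]\label{lem:iso}
If $f,\chi_S\in BV^\alpha(\R^n)$ and $s>0$, then
\[
\|f-\beta_s*f\|_{L^1}\le Cs^\alpha|D^\alpha f|(\R^n),\qquad
|S|^{1-\frac\alpha n}\le C|D^\alpha\chi_S|(\R^n).
\]
\end{lemma}

\begin{proof}
By~\cite[Theorem~3.8]{CS19} we may assume $f\in C^\infty_c(\R^n)$. The inversion formula in~\cite[Section~3.6]{CS19} reads $f=J*\nabla^\alpha f$, where $J(z)=\mu_{n,-\alpha}z|z|^{\alpha-n-1}$ and $\mu_{n,-\alpha}\le C$. Since $\beta$ is even, Taylor's formula gives $|J-\beta*J|(z)\le C|z|^{\alpha-n-2}$ for $|z|\ge2$. Also $\int_{B_3}|J|\le C$. By scaling, $\|J-\beta_s*J\|_{L^1}\le Cs^\alpha$, which proves the first inequality.

Since $\beta_s*\chi_S\le Cs^{-n}|S|$, we deduce that $|S|\le Cs^\alpha|D^\alpha\chi_S|(\R^n)+Cs^{-n}|S|^2$. It remains to choose $s^n=2C|S|$.
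\end{proof}

\section{Minimisers of the fractional Caccioppoli perimeter}\label{sec:min}

\subsection{Definition and existence}

Suppose that $D^\alpha\chi_E$ and $D^\alpha\chi_F$ are Radon measures in $A$ and that $E\triangle F\Subset A$. By~\eqref{eq:far}, their difference is a finite measure. Hence $|D^\alpha\chi_E|-|D^\alpha\chi_F|$ is a finite signed measure in $A$, and the following definition makes sense.

\begin{definition}[$\Lambda$-minimiser]\label{def:min}
Let $\Lambda\ge0$ and let $\Omega\subset\R^n$ be open. A set $E$ is a \emph{$\Lambda$-minimiser in $\Omega$} if there is an open set $A\supset\Omega$ such that $D^\alpha\chi_E$ is a Radon measure in $A$ and
\[
\big(|D^\alpha\chi_E|-|D^\alpha\chi_F|\big)(A)\le\Lambda\,|E\triangle F|
\]
whenever $D^\alpha\chi_F$ is a Radon measure in $A$ and $E\triangle F\Subset\Omega$. If $\Lambda=0$ we call $E$ a \emph{minimiser}. We write $E\in\A_\alpha(B_r(x))$ if $E$ is a $\Lambda$-minimiser in some $\Omega\Supset B_r(x)$ and $\Lambda r^\alpha\le1$.
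\end{definition}

The classes $\A_\alpha$ are invariant under rigid motions, dilations and passage to the complement. Moreover $\A_\alpha(B)\subset\A_\alpha(\tilde B)$ for balls $\tilde B\subset B$.

For example, let $\theta\in(0,1]$ and let $E$ minimise $|D^\alpha\chi_E|(\R^n)/|E|^\theta$ among the subsets of $\Omega$ of positive finite measure. Since $t^\theta\ge\min\{t,1\}$, the set $E$ is a $\Lambda$-minimiser in $\Omega$ with $\Lambda=|D^\alpha\chi_E|(\R^n)/|E|$. This covers isoperimetric and Cheeger sets.

\begin{proposition}[Plateau's problem]\label{prop:existence}
Let $\Omega\Subset A$ be open sets and let $D^\alpha\chi_{E_0}$ be a Radon measure in~$A$. Then there is a minimiser $E$ in $\Omega$, relative to $A$, which coincides with $E_0$ almost everywhere outside~$\Omega$.
\end{proposition}

\begin{proof}
We minimise $(|D^\alpha\chi_E|-|D^\alpha\chi_{E_0}|)(A)$ among sets equal to $E_0$ outside $\Omega$. Take $U$ open with $\Omega\Subset U\Subset A$. By~\eqref{eq:far}, the functional is the sum of $|D^\alpha\chi_E|(U)$ and of a bounded term which is continuous for the $L^1$ distance. Along a minimising sequence, the functions $\chi_{E_k}-\chi_{E_0}$ are therefore bounded in $BV^\alpha(\R^n)$, and they vanish outside $\Omega$. We conclude by compactness and lower semicontinuity~\cite[Theorem~3.16 and Proposition~4.3]{CS19}.
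\end{proof}

\subsection{Density estimates}

Minimality will be used only through the following inequality.

\begin{lemma}[Comparison in balls]\label{lem:comp}
Let $E$ be a $\Lambda$-minimiser in $\Omega$ and let $B\Subset\Omega$ be a ball. If $D^\alpha\chi_F$ is a Radon measure in a neighbourhood of $\overline B$, then
\begin{equation}\label{eq:comp}
|D^\alpha\chi_E|(B)\le|D^\alpha\chi_F|(B)+\int_{E\triangle F}\D\chi_B\,dy+\Lambda\,|(E\triangle F)\cap B|.
\end{equation}
\end{lemma}

\begin{proof}
Let $\tilde F:=(F\cap B)\cup(E\setminus B)$. Lemma~\ref{lem:cut} with $f=\chi_F-\chi_E$ gives
\[
D^\alpha\chi_{\tilde F}=\chi_BD^\alpha\chi_F+\chi_{A\setminus B}D^\alpha\chi_E+Z\,\Leb n,
\qquad\|Z\|_{L^1}\le\int_{E\triangle F}\D\chi_B\,dy.
\]
It remains to use $\tilde F$ as a competitor.
\end{proof}

\begin{theorem}[Energy and density estimates]\label{thm:density}
If $E\in\A_\alpha(B_r(x))$, then:
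\begin{enumerate}[\indent(i)]
\item $|D^\alpha\chi_E|(B_r(x))+|D^\alpha\chi_{E\cap B_r(x)}|(\R^n)\le Cr^{n-\alpha}$;
\item $|E\cap B_r(x)|\ge cr^n$ and $|B_r(x)\setminus E|\ge cr^n$, provided that $x\in\de E$;
\item $\displaystyle\int_{B_{r/2}(x)}\big(\D\chi_E+\mu\dist(\cdot,\de E)^{-\alpha}\big)\,dy\le Cr^{n-\alpha}$.
\end{enumerate}
In particular, a $\Lambda$-minimiser $E$ in $\Omega$ satisfies $D^\alpha\chi_E=V_E\,\Leb n$ in $\Omega$ and $\Haus{n-\alpha}(\de E\cap\Omega)=0$.
\end{theorem}

\begin{proof}
\textit{Step~1: proof of~(i)}. Let $B\subset B_r(x)$ be a ball. By~\eqref{eq:comp} with $F=\varnothing$ and Lemma~\ref{lem:cut},
\begin{equation}\label{eq:remove}
|D^\alpha\chi_E|(B)+|D^\alpha\chi_{E\cap B}|(\R^n)\le3\int_E\D\chi_B\,dy+2r^{-\alpha}|E\cap B|.
\end{equation}
Thus (i) follows from~\eqref{eq:ball}.

\smallskip

\textit{Step~2: proof of~(ii)}. Let $B_{2\rho}(y)\subset B_r(x)$ and write $T(\rho)=T(E,y,\rho)$. Apply Lemma~\ref{lem:iso} and~\eqref{eq:remove} to $E\cap B_s(y)$, and average over $s\in(\rho,2\rho)$. By~\eqref{eq:average},
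\[
|E\cap B_\rho(y)|^{1-\frac\alpha n}\le C\rho^{n-\alpha}\,T(\rho).
\]
Hence, if $T(\rho)\le1$,
\[
T(\rho/2)\le2^{-\alpha}T(\rho)+2^n\rho^{-n}|E\cap B_\rho(y)|\le\big(2^{-\alpha_0}+CT(\rho)^{\alpha_0/n}\big)T(\rho).
\]
So there is $c_0>0$ such that $T(\rho)<c_0$ implies $T(2^{-j}\rho)\to0$, and then $E$ has density zero at~$y$.

The tail is continuous in $y$. If $T(E,x,\rho)<c_0$ for some $\rho\le r/3$, then $E$ has density zero at all points near $x$, so that $x\notin\de E$. Therefore $T(E,x,r/M)\ge c_0$ for all $M\ge3$. The bound for $E$ now follows from~\eqref{eq:tail} with $M$ large, and the same argument applies to the complement.

\smallskip

\textit{Step~3: proof of~(iii)}. By (ii) and Lebesgue's Density Theorem, $|\de E\cap B_r(x)|=0$. Let $d:=\dist(\cdot,\de E)$. Since $\D\chi_E\le C\mu d^{-\alpha}$, it is enough to bound the integral of $\mu d^{-\alpha}$ over $S:=B_{r/2}(x)\cap\{0<d<r/10\}$.

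Let $y\in S$. In $B_{d(y)/2}(y)$ the field $V_E$ is smooth, and
\[
\div V_E(z)=(1+\alpha)\mu\int\frac{\chi_E(\xi)-\chi_E(y)}{|\xi-z|^{n+1+\alpha}}\,d\xi.
\]
The integrand has a fixed sign. By (ii), applied at a point of $\de E$ nearest to $y$, we get $|\div V_E|\ge c\mu\,d(y)^{-1-\alpha}$ in this ball. Integrating by parts against a bump function, we obtain
\[
\mu\,d(y)^{-\alpha}\le Cd(y)^{-n}\int_{B_{d(y)/2}(y)}|V_E|\,dz.
\]
If $z\in B_{d(y)/2}(y)$, then $|y-z|<d(z)\le2d(y)$. By Fubini's Theorem and (i),
\[
\int_S\mu d^{-\alpha}\,dy\le C\int_{B_r(x)\setminus\de E}|V_E|\,dz\le Cr^{n-\alpha}.
\]
This proves (iii). It also shows that locally $|\{d<s\}|=o(s^\alpha)$ as $s\to0$, which gives the last assertion.
\end{proof}

\subsection{Compactness}

We use the convention $D^1=D$.

\begin{corollary}[Compactness]\label{cor:compact}
Let $\alpha_k\to\bar\alpha\in[\alpha_0,1]$, $R_k\to+\infty$ and $E_k\in\A_{\alpha_k}(B_{R_k})$. Then, up to a subsequence, $E_k\to E$ in $L^1_\loc(\R^n)$, $\de E_k\to\de E$ in the sense of Kuratowski, and $D^{\alpha_k}\chi_{E_k}\rightharpoonup D^{\bar\alpha}\chi_E$ locally as Radon measures. The set $E$ satisfies the estimates of Theorem~\ref{thm:density}(ii) in all balls centred on~$\de E$.
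\end{corollary}

\begin{proof}
By Theorem~\ref{thm:density}(i) and Lemma~\ref{lem:iso}, the functions $\chi_{E_k\cap B_\rho}$ are uniformly close in $L^1$ to their mollifications, so they are precompact. A limit of points of $\de E_k$ inherits the density estimates, and so lies in $\de E$. Conversely, every ball centred on $\de E$ meets $\de E_k$ for large~$k$.

Finally, the measures are locally bounded, and $\div^{\alpha_k}\varphi\to\div^{\bar\alpha}\varphi$ in $L^1$ for every test field~$\varphi$. This follows by dominated convergence if $\bar\alpha<1$, and it is proved in~\cite{CS23} if $\bar\alpha=1$.
\end{proof}

\section{Excess and Lipschitz approximation}\label{sec:lip}

\subsection{Excess and flatness}

\begin{definition}[Excess]
The \emph{excess} of $E\in\A_\alpha(B_r(x))$ in the direction $\nu\in\mathbb S^{n-1}$ is
\[
\exc(x,r,\nu):=r^{\alpha-n}\int_{B_r(x)}\big(|V_E|-\nu\cdot V_E\big)\,dy.
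\]
We write $\exc(x,r):=\exc(x,r,e_n)$ and $\X(v):=|v|-v_n$ for $v\in\R^n$. We say that $E$ is \emph{$\lambda$-flat in $B_r(x)$} if the points $y\in B_r(x)$ with $y_n-x_n>\lambda r$ are interior to $E$, and those with $y_n-x_n<-\lambda r$ are exterior to~$E$.
\end{definition}

The function $\X$ is non-negative, positively $1$-homogeneous and $2$-Lipschitz. A direct computation gives $V_H(x)=w(x_n)e_n$, where
\begin{equation}\label{eq:w}
w(t):=\frac\mu{n-1+\alpha}\int_{\R^{n-1}}\frac{dh}{(|h|^2+t^2)^{\frac{n-1+\alpha}2}}=c_\alpha|t|^{-\alpha},
\qquad c\mu\le c_\alpha\le C\mu.
\end{equation}

\begin{lemma}[Flatness implies small excess]\label{lem:flat-exc}
If $E\in\A_\alpha(B_{2\rho}(x))$, then
\[
\exc(x,\rho,\nu)\le C\,T\big(E\triangle(x+H_\nu),x,\rho\big).
\]
\end{lemma}

\begin{proof}
Let $F=x+H_\nu$ and $B=B_s(x)$, with $s\in(\rho,2\rho)$. Since $|V_F|=\nu\cdot V_F$, Lemmas~\ref{lem:cut} and~\ref{lem:comp} give
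\begin{align*}
\int_B\big(|V_E|-\nu\cdot V_E\big)\,dy
&=|D^\alpha\chi_E|(B)-|D^\alpha\chi_F|(B)+\nu\cdot D^\alpha(\chi_F-\chi_E)(B)\\
&\le2\int_{E\triangle F}\D\chi_B\,dy+\rho^{-\alpha}|(E\triangle F)\cap B|.
\end{align*}
Now average in $s$ and use~\eqref{eq:average}.
\end{proof}

\begin{lemma}[Small excess implies flatness]\label{lem:exc-flat}
For every $\lambda\in(0,1)$ there are $M\ge2$ and $\eta>0$ with the following property. If $E\in\A_\alpha(B_{Mr}(x))$, $x\in\de E$ and $\exc(x,Mr)\le\eta$, then $E$ is $\lambda$-flat in~$B_r(x)$.
\end{lemma}

\begin{proof}
Otherwise there are sets $E_k\in\A_{\alpha_k}(B_k)$, not $\lambda$-flat in $B_1$, with $0\in\de E_k$ and $\int_{B_k}\X(V_{E_k})\to0$. Let $E$ and $\bar\alpha$ be as in Corollary~\ref{cor:compact}, so that $0\in\de E$. It is enough to show that $E=H$, since the convergence of the sets and of their boundaries then gives a contradiction.

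Since $|v'|^2\le2|v|\X(v)$ and $v_n\ge-\X(v)$, we have $D_i^{\bar\alpha}\chi_E=0$ for $i<n$ and $D_n^{\bar\alpha}\chi_E\ge0$. If $\bar\alpha=1$, this gives $E=H$.

Let $\bar\alpha<1$. For a bounded function $f$ with locally finite fractional variation, $D_i^{\bar\alpha}f=0$ implies $D_if=0$, see~\cite[Proposition~1.8]{CS24}. Hence $E=\R^{n-1}\times I$. The density estimates give $|\de E|=0$, so we may take $I$ open and non-empty.

Suppose that a component of $I$ has a finite right endpoint~$t$. At the point $x=(0,t-s)$, with $s>0$ small, we have
\[
V_E(x)\cdot e_n=-\int_{\R^n\setminus E}K(y-x)\cdot e_n\,dy.
\]
The part of $\R^n\setminus E$ below the component gives a contribution which is bounded as $s\to0$. The part above it contributes at most $-c\mu s^{-\bar\alpha}$, by the density estimate at~$(0,t)$. This contradicts $D_n^{\bar\alpha}\chi_E\ge0$. Hence $I=(0,+\infty)$.
\end{proof}

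\subsection{Lipschitz approximation}

For $g\colon\R^{n-1}\to\R$ we let $G_g:=\{x_n>g(x')\}$.

\begin{theorem}[Lipschitz approximation]\label{thm:lip}
For every $\lambda\in(0,\frac1{10}]$ there are $M_1\ge30$ and $\eta,\eta_1>0$ with the following property. Assume that $E\in\A_\alpha(B_{M_1r})$, that $\de E$ meets $B_{\lambda r/10}$, and that $\exc(0,M_1r)\le\eta_1$. Then there are a compactly supported function $g$ with $\Lip(g)\le\lambda$ and at most countably many disjoint balls $B_{r_j}(x_j)$ such that
\[
x_j\in\de E\cap B_{3r},\qquad r_j\le r,\qquad\exc(x_j,r_j)\ge\eta,
\]
and
\[
(E\triangle G_g)\cap B_r\subset\de E\cup\bigcup_jB_{10r_j}(x_j).
\]
\end{theorem}

\begin{proof}
Let $M$ and $\eta$ be given by Lemma~\ref{lem:exc-flat} for $\lambda':=\lambda/10$. Set $M_1:=15M$ and $\eta_1:=\eta M_1^{-n}$.

\smallskip

\textit{Step~1: the balls}. For $x\in\de E\cap B_{3r}$, let $s(x)$ be the largest $\rho\in(0,12Mr]$ with $\exc(x,\rho)\ge\eta$, and let $s(x)=0$ if there is none. The choice of $\eta_1$ gives $s(x)\le r$. By Lemma~\ref{lem:exc-flat},
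\begin{equation}\label{eq:stop}
\text{$E$ is $\lambda'$-flat in $B_d(x)$ whenever $d>0$ and $s(x)\le d\le12r$.}
\end{equation}
Vitali's Covering Lemma gives disjoint balls $B_{r_j}(x_j)$, with $r_j=s(x_j)>0$, such that the balls $B_{5r_j}(x_j)$ cover $\{s>0\}$. Let $\Sigma$ consist of the centres $x_j$ and of the points of $\de E\cap B_{3r}$ outside $\bigcup_jB_{5r_j}(x_j)$.

\smallskip

\textit{Step~2: the function}. If $p\ne\bar p$ belong to $\Sigma$, then $|p-\bar p|\ge s(p)$. So~\eqref{eq:stop} with $d=2|p-\bar p|$ gives $|p_n-\bar p_n|\le3\lambda'|p'-\bar p'|$. Applying~\eqref{eq:stop} with $d=4r$ at a point of $\de E\cap B_{\lambda'r}$, we also get $|p_n|\le5\lambda'r$. Thus $\Sigma$ lies on the graph of a $3\lambda'$-Lipschitz function bounded by $5\lambda'r$. We obtain $g$ by multiplying it by a $\frac1r$-Lipschitz cut-off function, equal to $1$ on $B'_{3r}$ and to $0$ outside~$B'_{4r}$.

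\smallskip

\textit{Step~3: the inclusion}. Let $x\in B_r$ lie outside $\de E$ and outside all the balls $B_{10r_j}(x_j)$. Let $y\in\de E\cap B_{3r}$ be a point of $\de E$ nearest to~$x$. Put $p=x_j$ if $y\in B_{5r_j}(x_j)$ for some $j$, and $p=y$ otherwise. In both cases $p\in\Sigma$, and $d:=|x-p|<4r$ satisfies $s(p)\le d\le2|x-y|$.

By~\eqref{eq:stop}, $E$ is $\lambda'$-flat in $B_{2d}(p)$. So the segment with endpoints $(x',p_n\pm3\lambda'd)$ meets $\de E$, and $|x-y|\le|x_n-p_n|+3\lambda'd$. It follows that $|x_n-p_n|>\lambda d$. Hence each of the conditions $x\in E$ and $x\in G_g$ is equivalent to $x_n>p_n$.
\end{proof}

\section{The energy of a Lipschitz epigraph}\label{sec:graphs}

\subsection{Linearisation}

In this section $x',h\in\R^{n-1}$ and $t\in\R$. Double integrals are taken with respect to $dx'\,dt$, and $w=w(t)$ is as in~\eqref{eq:w}. For a function $a(x',h)$ we set
\[
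N[a](x',t):=\mu\int\frac{|a(x',h)|}{(|h|+|t|)^{n+\alpha}}\,dh,\qquad
q[a](x',t):=\mu\int\frac{|a(x',h)|^2}{|h|\,(|h|+|t|)^{n+\alpha}}\,dh.
\]
For $f\in\Lip_c(\R^{n-1})$ we let $\delta_hf(x'):=f(x'+h)-f(x')$ and
\[
N_f:=N[\delta_hf],\qquad q_f:=q[\delta_hf],\qquad[f]^2:=\int|\xi|^{1+\alpha}|\hat f(\xi)|^2\,d\xi.
\]
Since $\mu\int|h|(|h|+|t|)^{-n-\alpha}dh\le Cw$, we have
\begin{equation}\label{eq:Nq}
N[a]^2\le Cw\,q[a],\qquad N_f\le C\Lip(f)\,w,\qquad q_f\le C\Lip(f)^2\,w.
\end{equation}
Integrating in $t$, and using Plancherel's Theorem and $\mu\le C(1-\alpha)$, we also get
\begin{equation}\label{eq:qnorm}
\iint q_f\le C\mu\int\!\!\int\frac{|\delta_hf(x')|^2}{|h|^{n+\alpha}}\,dh\,dx'\le C[f]^2.
\end{equation}
Finally, we straighten the graph by setting
\[
V_f(x',t):=V_{G_f}(x',f(x')+t),\qquad Lf(x',t):=-\int K(h,-t)\,\delta_hf(x')\,dh,
\]
and we write $L'f$ for the first $n-1$ components of $Lf$.

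\begin{lemma}[Linearisation]\label{lem:lin}
Let $f\in\Lip_c(\R^{n-1})$. If $\Lip(f)\le\frac12$, then
\begin{equation}\label{eq:Vf}
V_f=we_n-\int_{\R^{n-1}}\int_0^{\delta_hf(x')}K(h,s-t)\,ds\,dh
\end{equation}
and
\begin{equation}\label{eq:lin}
|V_f-we_n|+|Lf|\le CN_f,\qquad|V_f-we_n-Lf|\le Cq_f.
\end{equation}
With no restriction on $\Lip(f)$, we have
\begin{equation}\label{eq:coercive}
[f]^2\le C\iint_{\{|t|<2\}}\frac{|L'f|^2}w+C\|f\|_{L^2}^2,
\end{equation}
and there is a constant $m_\alpha\in[c,C]$ such that, for all $\varphi\in C^\infty_c(\R^{n-1})$,
\begin{equation}\label{eq:bilinear}
\iint\frac{L'f\cdot L'\varphi}w=m_\alpha\int f\,(-\Delta)^{\frac{1+\alpha}2}\varphi\,dx'.
\end{equation}
\end{lemma}

\begin{proof}
Formula~\eqref{eq:Vf} follows by comparing $G_f$ with the half-space $\{y_n>f(x')\}$. It implies~\eqref{eq:lin}, because for $|s|\le|h|/2$ we have
\begin{equation}\label{eq:K}
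|K(h,s-t)|\le\frac{C\mu}{(|h|+|t|)^{n+\alpha}},\qquad
|K(h,s-t)-K(h,-t)|\le\frac{C\mu|s|}{(|h|+|t|)^{n+1+\alpha}}.
\end{equation}

Let $P(h)$ be the probability density proportional to $(1+|h|^2)^{-\frac{n-1+\alpha}2}$, which is the Poisson kernel of~\cite{CaS07}, and let $P_t:=|t|^{1-n}P(\cdot/|t|)$. By~\eqref{eq:w}, the horizontal part of $K(h,-t)$ is $-w\nabla P_t(h)$. Hence
\[
L'f=-w\,P_t*\nabla f.
\]
Convolution with $P_t$ is a Fourier multiplier $p(|t||\xi|)$. The densities $P$ are tight for $\alpha\ge\alpha_0$, so there is $t_0\in(0,1)$, independent of $\alpha$, such that $p\ge\frac12$ on $[0,t_0]$. Therefore
\[
|\xi|^2\int_{\{|t|<t_0/|\xi|\}}w(t)\,p(|t||\xi|)^2\,dt\ge\frac{c\,c_\alpha}{1-\alpha}\,|\xi|^{1+\alpha}\ge c\,|\xi|^{1+\alpha}.
\]
Used for $|\xi|\ge1$, this gives~\eqref{eq:coercive}. Plancherel's Theorem and scaling give~\eqref{eq:bilinear} with $m_\alpha=\int_\R w(t)\,p(|t|)^2\,dt\ge c$. The upper bound on $m_\alpha$ follows from $|L'f|^2/w\le Cq_f$ and~\eqref{eq:qnorm}.
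\end{proof}

On the ball $\{|v-we_n|\le w/2\}$ the function $\X$ is smooth, and
\begin{equation}\label{eq:X}
c\frac{|v'|^2}w\le\X(v)\le C\frac{|v'|^2}w,\qquad
|D^2\X(v)|\le\frac Cw,\qquad
\Big|\nabla\X(v)-\frac{(v',0)}w\Big|\le C\frac{|v-we_n|^2}{w^2}.
\end{equation}
By~\eqref{eq:Nq} and~\eqref{eq:lin}, there is $\lambda_0\in(0,\frac1{10}]$ such that $\Lip(f)\le2\lambda_0$ implies $|V_f-we_n|\le w/4$. For such $f$ we get
\begin{equation}\label{eq:XV}
c\frac{|V_f'|^2}w\le\X(V_f)\le Cq_f,\qquad
|\nabla\X(V_f)|\le C\frac{N_f}w,\qquad
\Big|\nabla\X(V_f)-\frac{(L'f,0)}w\Big|\le C\frac{q_f}w.
\end{equation}
We shall also use that, for all $v\ne0$ and $u_1,u_2\in\R^n$,
\begin{equation}\label{eq:mixed}
\big|\X(v+u_1+u_2)-\X(v+u_1)-\X(v+u_2)+\X(v)\big|\le C\frac{|u_1||u_2|}{|v|}.
\end{equation}
If $|u_1|,|u_2|\le|v|/4$, this follows from the bound on the Hessian of the norm. Otherwise it holds because the left-hand side is at most $2\min\{|u_1|,|u_2|\}$.

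\subsection{Localised coercivity}

For $\rho>0$ we set
\[
\|g\|_\rho^2:=\rho^n\int\frac{g(y)^2}{(\rho+|y|)^{n+1+\alpha}}\,dy.
\]
Let $\zeta\colon\R^{n-1}\to[0,1]$ be Lipschitz and vanish outside $B'_4$. Then
\[
\delta_h(\zeta g)=\zeta\,\delta_hg+a_\zeta,\qquad a_\zeta(x',h):=g(x'+h)\,\delta_h\zeta(x'),
\]
and we claim that
\begin{equation}\label{eq:comm}
\iint_{\{|t|<5\}}q[a_\zeta]\le C(1+\Lip(\zeta))^2\,\|g\|_1^2.
\end{equation}
Indeed, put $y=x'+h$ and integrate first in $x'$ and $t$. For $|y|\le8$ the coefficient of $g(y)^2$ is at most $C\mu\int\min\{\Lip(\zeta)^2|h|^2,1\}|h|^{-n-\alpha}\,dh$. For $|y|>8$ it is at most $C|y|^{-n-1-\alpha}$.

Fix $\zeta_1\in C^\infty_c(B'_2;[0,1])$ equal to $1$ on $B'_1$, and let $\zeta_\rho:=\zeta_1(\cdot/\rho)$.

\begin{lemma}[Localised coercivity]\label{lem:coercive}
If $\lambda_0$ is small enough, then every $g\in\Lip_c(\R^{n-1})$ with $\Lip(g)\le\lambda_0$ satisfies
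\[
\iint_{\Cyl_\rho}q_g+[\zeta_\rho g]^2\le C\iint_{\Cyl_{2\rho}}\X(V_g)+C\|g\|_\rho^2\qquad\text{for all }\rho>0.
\]
\end{lemma}

\begin{proof}
By scaling we may take $\rho=1$. Write $\zeta=\zeta_1$. From~\eqref{eq:lin}, \eqref{eq:Nq} and~\eqref{eq:XV} we get
\[
\frac{|L'(\zeta g)|^2}w\le C\zeta^2\,\frac{|V_g'|^2+q_g^2}w+Cq[a_\zeta]\le C\zeta^2\X(V_g)+C\lambda_0^2\,\zeta^2q_g+Cq[a_\zeta].
\]
Moreover $\zeta^2q_g\le2q_{\zeta g}+2q[a_\zeta]$. Integrate over $\{|t|<2\}$ and use~\eqref{eq:coercive}, \eqref{eq:qnorm} and~\eqref{eq:comm}. This gives
\[
[\zeta g]^2\le C\iint_{\Cyl_2}\X(V_g)+C\lambda_0^2[\zeta g]^2+C\|g\|_1^2.
\]
For $\lambda_0$ small the middle term can be absorbed. The bound on $\iint_{\Cyl_1}q_g$ follows from the inequality for $\zeta^2q_g$ above.
\end{proof}

From now on $\lambda_0$ is fixed, and $M_1,\eta,\eta_1$ denote the constants of Theorem~\ref{thm:lip} for $\lambda=\lambda_0$.

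\section{Decay of the excess}\label{sec:decay}

\subsection{The total excess}

In this section $\ell$ always denotes an affine function on $\R^n$ with $|\nabla\ell|=1$. For $E\in\A_\alpha(B_r(x))$ we set
\begin{align*}
\Theta(x,r,\ell)&:=\exc(x,r,\nabla\ell)+r^{-n-1}\int_{(E\triangle\{\ell>0\})\cap B_r(x)}|\ell|\,dy,\\
\Theta(x,r)&:=\inf\big\{\Theta(x,r,\ell):|\ell(x)|\le r/2\big\}.
\end{align*}
These quantities are scale invariant. We omit $x$ when $x=0$.

\begin{lemma}[Change of half-space]\label{lem:change}
Let $E\in\A_\alpha(B_r)$ and let $d:=r^{-1}\sup_{B_r}|\ell_1-\ell_2|$. Then:
\begin{enumerate}[\indent(i)]
\item $|(E\triangle\{\ell_1>0\})\cap B_r|\le Cr^n\,\Theta(r,\ell_1)^{1/2}$;
\item $\Theta(r,\ell_2)\le C\Theta(r,\ell_1)+Cd^2$;
\item $d^2\le C\Theta(r,\ell_1)+C\Theta(r,\ell_2)$, provided that $|\ell_1(0)|\le r/2$ and $|\ell_2(0)|\le r$.
\end{enumerate}
\end{lemma}

\begin{proof}
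Let $r=1$. The measure in (i) is at most $Cs+s^{-1}\Theta(1,\ell_1)$ for every $s>0$, which proves~(i).

For the excess in (ii), use the identity $|v|-\nu\cdot v=\frac12|v|\,\big|\frac v{|v|}-\nu\big|^2$ and Theorem~\ref{thm:density}(i). For the other term, the slab $\{|\ell_2|\le2d\}$ contributes at most $Cd^2$. Outside it, $\ell_1$ and $\ell_2$ have the same sign and $|\ell_2|\le2|\ell_1|$.

Finally, (iii) follows from (i) and the inequality $d\le C|(\{\ell_1>0\}\triangle\{\ell_2>0\})\cap B_1|$. By compactness, it is enough to check the latter for small $d$. In that case one hyperplane is the graph of a small affine function over the other, and the $L^1$ norm of this function on a disc of fixed radius controls its coefficients.
\end{proof}

\subsection{Blow-up sequences}

We call \emph{blow-up sequence} a sequence of exponents $\alpha=\alpha_k\in[\alpha_0,1)$, radii $R=R_k\to+\infty$ and sets $E=E_k\in\A_\alpha(B_{2R})$ such that, for some constant $C_0$,
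\begin{equation}\label{eq:H}
\Theta(\rho,x_n)\le C_0\,\eps^2\rho^{2\gamma}\quad\text{for all }1\le\rho\le R,
\qquad\text{where }\eps:=R^{-\gamma}.
\end{equation}
We drop the index $k$ and always take it large. The symbol $o(\cdot)$ refers to $k\to+\infty$. Up to the end of Proposition~\ref{prop:strong}, constants may also depend on~$C_0$.

Since $2\gamma<\alpha_0$, we have $R^{-\alpha}=o(\eps^2)$. Suppose that $E\triangle F$ is contained in a fixed ball and that $\D\chi_F\in L^1_\loc(B_{2R})$. Then $\D\chi_{B_R}\le CR^{-\alpha}$ on $E\triangle F$, so Lemmas~\ref{lem:cut} and~\ref{lem:comp} with $B=B_R$ give
\begin{equation}\label{eq:almost}
\int_{B_R}\X(V_E)\,dx\le\int_{B_R}\X(V_F)\,dx+o(\eps^2).
\end{equation}

\begin{lemma}[Decomposition]\label{lem:decomp}
Along a blow-up sequence there are $g\in\Lip_c(\R^{n-1})$ with $\Lip(g)\le\lambda_0$ and $g\to0$ locally uniformly, such that $G:=G_g$ and $b:=\chi_E-\chi_G$ satisfy
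\begin{align}
\int_{B_\rho}|b|\,dx&\le C\eps^2\rho^{n+2\gamma}&&\text{for }\rho\ge1,\label{eq:B1}\\
\int_{B_\rho}\D b\,dx&\le C\eps^2\rho^{n-\alpha+2\gamma}&&\text{for }1\le\rho\le R,\label{eq:B2}\\
\int_{B'_\rho}g^2\,dx'&\le C\eps^2\rho^{n+1+2\gamma}&&\text{for }\rho\ge1,\label{eq:B3}\\
\iint_{\Cyl_\rho}q_g&\le C\eps^2\rho^{n-\alpha+2\gamma}&&\text{for }\rho\ge1.\label{eq:B4}
\end{align}
Moreover, for every fixed $\rho\ge1$, we have $\int_{B_\rho}|b|\,dx=o(\eps^2)$ and $[\zeta_\rho g]\le C_\rho\,\eps$.
\end{lemma}

\begin{proof}
Let $r:=\theta R$, where $\theta>0$ is a small constant. By~\eqref{eq:H} we have $\exc(0,M_1r)\le C_0(M_1\theta)^{2\gamma}\le\eta_1$. Also $\de E$ meets $B_1$, by Lemma~\ref{lem:change}(i). So Theorem~\ref{thm:lip} provides $g$ and the balls $B_{r_j}(x_j)$.

If $\rho\ge r/6$, then $\eps^2\rho^{2\gamma}\ge c$. In this range the four estimates follow from $|b|\le1$, Theorem~\ref{thm:density}(iii) and the Lipschitz bound on $g$, once we know that $g(0)\to0$. We may therefore assume $\rho\le r/6$ in each of them.

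\smallskip

\textit{Step~1: the function $b$}. Let $\rho_j:=\max\{1,|x_j|+r_j\}\le4r$. By~\eqref{eq:H},
\[
\eta\,(r_j/\rho_j)^{n-\alpha}\le C_0(\rho_j/R)^{2\gamma}.
\]
Hence $r_j\le\rho_j/100$ if $\theta$ is small, and $r_j\to0$ uniformly among the balls with $\rho_j$ bounded. Let $\mathcal J_\rho$ be the set of indices $j$ such that $B_{10r_j}(x_j)$ meets~$B_\rho$. For $j\in\mathcal J_\rho$ and $\rho\ge1$ we get $\rho_j\le2\rho$. Since the balls are disjoint,
\[
\sum_{j\in\mathcal J_\rho}r_j^{n-\alpha}\le\frac1\eta\int_{B_{2\rho}}\X(V_E)\,dx\le C\eps^2\rho^{n-\alpha+2\gamma}\qquad\text{for }1\le\rho\le r.
\]
As $\int_{B_\rho}|b|\le C\sum_{j\in\mathcal J_\rho}r_j^n$, this proves~\eqref{eq:B1} and its improvement for fixed~$\rho$.

We now split the double integral in~\eqref{eq:B2}. If $x\in B_\rho$, $y\in B_{2\rho}$ and $b(x)\ne b(y)$, then, up to null sets, one of the two points lies in $B_{10r_j}(x_j)$ for some $j\in\mathcal J_{2\rho}$. By Theorem~\ref{thm:density}(iii) and the bound $\D\chi_G(x)\le Cw(x_n-g(x'))$, these pairs contribute at most
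\[
2\sum_{j\in\mathcal J_{2\rho}}\int_{B_{10r_j}(x_j)}(\D\chi_E+\D\chi_G)\,dx\le C\sum_{j\in\mathcal J_{2\rho}}r_j^{n-\alpha}.
\]
The pairs with $y\notin B_{2\rho}$ contribute at most
\[
C\rho^{-\alpha}\int_{B_\rho}|b|\,dx+C\rho^n\int_{\R^n\setminus B_{2\rho}}\frac{|b(y)|}{|y|^{n+\alpha}}\,dy.
\]
We estimate the last integral by~\eqref{eq:B1} on dyadic annuli, using $2\gamma<\alpha_0$. This proves~\eqref{eq:B2}.

\smallskip

\textit{Step~2: the function $g$}. We have
\begin{equation}\label{eq:height}
\frac12\int_{B'_\rho}\min\{|g|,\rho\}^2\,dx'=\int_{(G\triangle H)\cap\Cyl_\rho}|x_n|\,dx\le\int_{(E\triangle H)\cap B_{2\rho}}|x_n|\,dx+\rho\int_{B_{2\rho}}|b|\,dx.
\end{equation}
For fixed $\rho$ the right-hand side tends to zero. Since $\Lip(g)\le\lambda_0$, it follows that $g\to0$ locally uniformly, and that $|g|\le\rho$ on $B'_\rho$ for all $\rho\ge1$. Now~\eqref{eq:height} gives~\eqref{eq:B3}, and so $\|g\|_\rho^2\le C\eps^2\rho^{n-\alpha+2\gamma}$. Finally,
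\[
\iint_{\Cyl_{2\rho}}\X(V_g)\le\int_{B_{6\rho}}\X(V_G)\,dx\le\int_{B_{6\rho}}\big(\X(V_E)+2\D b\big)\,dx\le C\eps^2\rho^{n-\alpha+2\gamma}.
\]
The remaining claims follow from Lemma~\ref{lem:coercive}.
\end{proof}

Below we regard $w$ and $N_g$ also as functions of $x$, through the measure preserving substitution $t=x_n-g(x')$. Then $1+|x|$ is comparable to $1+|x'|+|t|$, and
\[
|V_G|\ge w/2,\qquad\D\chi_G\le Cw,\qquad w\ge c\mu(1+|x|)^{-\alpha}.
\]
By~\eqref{eq:Nq}, \eqref{eq:B4} and the Cauchy--Schwarz inequality, $\iint_{\Cyl_\rho}N_g\le C\eps\rho^{n-\alpha+\gamma}$ for $\rho\ge1$. Summing this bound and~\eqref{eq:B2} over dyadic scales, we get
\begin{equation}\label{eq:weighted}
\int_{\R^n}\frac{N_g}{(1+|x|)^n}\,dx\le C\eps,\qquad\int_{B_R}\frac{\D b}{(1+|x|)^n}\,dx\le C\eps^2.
\end{equation}
Note also that $\int_{B'_\rho}|g|\,dx'\le C\eps\rho^{n+\gamma}$ for $\rho\ge1$, by~\eqref{eq:B3}.

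\subsection{Harmonic approximation}

\begin{proposition}[Harmonic approximation]\label{prop:harmonic}
Every blow-up sequence has a subsequence along which $g/\eps$ converges in $L^2_\loc(\R^{n-1})$ to an affine function.
\end{proposition}

\begin{proof}
Fix $\varphi\in C^\infty_c(B'_{\rho_0})$, with $\rho_0\ge1$, and fix $\theta\in[-1,1]\setminus\{0\}$. Let $\tau:=\theta\eps$. In this proof constants may depend on~$\varphi$.

\smallskip

\textit{Step~1: the graph is almost minimal}. We claim that
\begin{equation}\label{eq:graphmin}
\iint\big(\X(V_{g+\tau\varphi})-\X(V_g)\big)\ge-o(\eps^2).
\end{equation}
Both terms are integrable, by~\eqref{eq:XV} and~\eqref{eq:qnorm}. Take $\zeta\in C^\infty_c((-2,2))$ equal to $1$ on $[-1,1]$, and let
\[
\Phi(x):=x+\tau\varphi(x')\zeta(x_n)e_n.
\]
This is a diffeomorphism, equal to the identity outside $U:=B_{\rho_0+2}$, and $\Phi(G)=G_{g+\tau\varphi}$. With $J:=\det D\Phi$, consider the linear operator
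\[
\nabla^\alpha_\Phi f(x):=J(x)\,\nabla^\alpha(f\circ\Phi^{-1})(\Phi(x))=\int(f(y)-f(x))\,K(\Phi(y)-\Phi(x))\,J(x)J(y)\,dy.
\]
Its kernel differs from $K(y-x)$ by at most $C|\tau|\mu|y-x|^{-n-\alpha}(\chi_U(x)+\chi_U(y))$. Therefore, by~\eqref{eq:B2},
\[
\int_{B_R}|\nabla^\alpha_\Phi b-\nabla^\alpha b|\,dx\le C|\tau|\int_U\D b\,dx\le C|\tau|\eps^2.
\]
Likewise, $W:=\nabla^\alpha_\Phi\chi_G-V_G$ is bounded by $C|\tau|\D\chi_G$ in $2U$ and by $C|\tau|\mu|x|^{-n-\alpha}$ outside~$2U$. Hence $|W|\le C|\tau|w(1+|x|)^{-n}$. By~\eqref{eq:mixed} with $v=V_G$, $u_1=W$ and $u_2=\nabla^\alpha b$,
\[
\X(\nabla^\alpha_\Phi\chi_E)-\X(V_E)\le\X(\nabla^\alpha_\Phi\chi_G)-\X(V_G)+\frac{C|\tau|\,\D b}{(1+|x|)^n}+2|\nabla^\alpha_\Phi b-\nabla^\alpha b|.
\]
We integrate over $B_R$. Since $\X$ is $1$-homogeneous, a change of variables gives
\[
\int_{B_R}\X(\nabla^\alpha_\Phi\chi_E)\,dx=\int_{B_R}\X(V_{\Phi(E)})\,dx,\qquad
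\int_{\R^n}\X(\nabla^\alpha_\Phi\chi_G)\,dx=\iint\X(V_{g+\tau\varphi}).
\]
The claim now follows from~\eqref{eq:almost} with $F=\Phi(E)$, from~\eqref{eq:weighted}, and from $\int_{\R^n\setminus B_R}|W|\le CR^{-\alpha}=o(\eps^2)$.

\smallskip

\textit{Step~2: expansion}. Let $Y:=V_{g+\tau\varphi}-V_g$. By~\eqref{eq:Vf}, \eqref{eq:K} and $|\delta_h\varphi|\le C|h|$,
\[
|Y|\le C|\tau|N_\varphi\le C|\tau|w,\qquad|Y-\tau L\varphi|\le C|\tau|(N_g+|\tau|w).
\]
By Taylor's formula, \eqref{eq:X} and~\eqref{eq:Nq},
\[
\X(V_{g+\tau\varphi})-\X(V_g)\le\tau\,\frac{L'g\cdot L'\varphi}w+\mathcal R+C\tau^2q_\varphi,
\qquad
\mathcal R:=\Big|\nabla\X(V_g)\cdot Y-\tau\frac{L'g\cdot L'\varphi}w\Big|.
\]
From~\eqref{eq:XV} and~\eqref{eq:lin} we obtain the two bounds
\[
\mathcal R\le C|\tau|\big(q_g+|\tau|N_g\big),\qquad\mathcal R\le C|\tau|\,\frac{N_gN_\varphi}w.
\]
Fix $\rho\ge2\rho_0$. The first bound and~\eqref{eq:B4} give $\iint_{\Cyl_\rho}\mathcal R=o(\eps^2)$.

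Outside $\Cyl_\rho$ we use the second bound. Where $x'\notin B'_{\rho_0}$ we have $N_\varphi\le Cw(|x'|+|t|)^{-n}$. Summing over dyadic scales, this region contributes at most $C|\tau|\eps\rho^{\gamma-\alpha}$. Where $x'\in B'_{\rho_0}$ we have $|t|\ge\rho$ and $N_\varphi\le Cw/|t|$, while
\[
\int_{B'_{\rho_0}}N_g(x',t)\,dx'\le C\int\frac{|g(y)|\,dy}{(|y|+|t|)^{n+\alpha}}+\frac C{|t|^{1+\alpha}}\int_{B'_{\rho_0}}|g|\,dx'\le C\eps|t|^{\gamma-\alpha}.
\]
So this region also contributes at most $C|\tau|\eps\rho^{\gamma-\alpha}$. Combining these estimates with~\eqref{eq:graphmin} and~\eqref{eq:bilinear}, and dividing by $\eps^2$, we find
\[
-o(1)\le\theta\,m_\alpha\int\frac g\eps\,(-\Delta)^{\frac{1+\alpha}2}\varphi\,dx'+C\theta^2+C|\theta|\rho^{\gamma-\alpha_0}.
\]
Both signs of $\theta$ are allowed, $|\theta|$ is arbitrarily small and $\rho$ is arbitrarily large. Hence
\begin{equation}\label{eq:weak}
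\int\frac g\eps\,(-\Delta)^{\frac{1+\alpha}2}\varphi\,dx'\to0.
\end{equation}

\smallskip

\textit{Step~3: the limit}. By Lemma~\ref{lem:decomp}, $g/\eps$ is locally bounded in $H^{1/2}$. Up to a subsequence, $\alpha\to\bar\alpha\in[\alpha_0,1]$ and $g/\eps\to\psi$ in $L^2_\loc$, with $\int_{B'_\rho}|\psi|\le C\rho^{n+\gamma}$ for $\rho\ge1$.

For $\alpha\in[\alpha_0,1]$ we have $|(-\Delta)^{\frac{1+\alpha}2}\varphi|\le C_\varphi(1+|x'|)^{-n-\alpha_0}$, where $C_\varphi$ is a Schwartz seminorm of~$\varphi$. Since $\gamma<\alpha_0$, we can pass to the limit in~\eqref{eq:weak}. We get $\int\psi\,(-\Delta)^{\frac{1+\bar\alpha}2}\varphi\,dx'=0$ for all test functions $\varphi$, and then for all Schwartz functions by density. Taking $\hat\varphi\in C^\infty_c(\R^{n-1}\setminus\{0\})$, we see that $\hat\psi$ is supported at the origin. So $\psi$ is a polynomial, and its degree is at most one by the growth bound.
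\end{proof}

\subsection{The height controls the excess}

\begin{proposition}[Small height implies small excess]\label{prop:strong}
Assume that a blow-up sequence satisfies $\int_{(E\triangle H)\cap B_\rho}|x_n|\,dx=o(\eps^2)$ for every fixed $\rho$. Then $\exc(0,2)=o(\eps^2)$.
\end{proposition}

\begin{proof}
By~\eqref{eq:height} and Lemma~\ref{lem:decomp}, the integrals of $g^2$ and of $|b|$ over fixed balls are $o(\eps^2)$. Together with~\eqref{eq:B1} and~\eqref{eq:B3}, this gives
\begin{equation}\label{eq:small}
\|g\|_1^2=o(\eps^2),\qquad\int\frac{|b(y)|}{(1+|y|)^{n+\alpha}}\,dy=o(\eps^2).
\end{equation}
We fix $\sigma\in(0,\frac16)$. The terms $o(\cdot)$ below may depend on~$\sigma$, while $C$ does not.

\smallskip

\textit{Step~1: the competitor}. By~\eqref{eq:B4}, there is $s\in[3,4-3\sigma]$ such that
\begin{equation}\label{eq:annulus}
\iint_{\{s<|x'|<s+3\sigma,\ |t|<5\}}q_g\le C\sigma\eps^2.
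\end{equation}
As in~\eqref{eq:average}, the average of $\D\chi_{\Cyl_{\bar s}}(y)$ over $\bar s\in(s+2\sigma,s+3\sigma)$ is at most $C\sigma^{-1}(1+|y|)^{-n-\alpha}$. By~\eqref{eq:small} we can choose $\bar s$ in this interval so that $Q:=\Cyl_{\bar s}$ satisfies
\begin{equation}\label{eq:cutb}
\int_Q|\nabla^\alpha(b\chi_{\R^n\setminus Q})|\,dx+\int_{\R^n\setminus Q}|\nabla^\alpha(b\chi_Q)|\,dx\le\int|b|\,\D\chi_Q\,dy=o(\eps^2).
\end{equation}
Let $\zeta$ be a $\frac1\sigma$-Lipschitz cut-off function, equal to $1$ on $B'_s$ and to $0$ outside $B'_{s+\sigma}$. Set
\[
\tilde g:=(1-\zeta)g,\qquad\tilde G:=G_{\tilde g},\qquad F:=(\tilde G\cap Q)\cup(E\setminus Q).
\]
Since $g\to0$ locally uniformly, we have $\Lip(\tilde g)\le2\lambda_0$ and $G\triangle\tilde G\subset B'_{s+\sigma}\times(-1,1)$. In particular, $\chi_F=\chi_{\tilde G}+b\chi_{\R^n\setminus Q}$.

\smallskip

\textit{Step~2: inside $Q$}. We have $q_{\tilde g}\le2(1-\zeta)^2q_g+2q[a_\zeta]$. By~\eqref{eq:cutb}, \eqref{eq:XV}, \eqref{eq:annulus}, \eqref{eq:comm} and~\eqref{eq:small},
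\[
\int_Q\X(V_F)\,dx\le C\iint_{\{|x'|<\bar s,\ |t|<5\}}q_{\tilde g}+o(\eps^2)\le C\sigma\eps^2+o(\eps^2).
\]

\smallskip

\textit{Step~3: outside $Q$}. Here we write
\[
V_F=V_G+W+\nabla^\alpha b-\nabla^\alpha(b\chi_Q),\qquad W:=\nabla^\alpha(\chi_{\tilde G}-\chi_G).
\]
The set $G\triangle\tilde G$ has measure $o(\eps)$ and lies at distance at least $\sigma$ from $\R^n\setminus Q$. Thus, outside $Q$,
\[
|W|\le o(\eps)\,\mu(1+|x|)^{-n-\alpha}\le o(\eps)\,w(1+|x|)^{-n}.
\]
By~\eqref{eq:mixed}, \eqref{eq:X} and~\eqref{eq:XV},
\[
\X(V_F)-\X(V_E)\le2|\nabla^\alpha(b\chi_Q)|+C\big(N_g+|W|+\D b\big)\frac{|W|}w.
\]
By~\eqref{eq:cutb} and~\eqref{eq:weighted}, the integral of the right-hand side over $B_R\setminus Q$ is $o(\eps^2)$.

Inserting Steps~2 and~3 in~\eqref{eq:almost}, we obtain $\int_Q\X(V_E)\,dx\le C\sigma\eps^2+o(\eps^2)$. Since $B_2\subset Q$ and $\sigma$ is arbitrary, the proof is complete.
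\end{proof}

\subsection{The decay estimate}

\begin{theorem}[Decay of the total excess]\label{thm:decay}
There is $R_0\ge4$ with the following property. Let $R\ge R_0$, $E\in\A_\alpha(B_R)$ and $0\in\de E$. If the inequality
\[
\Theta(\rho)\le(\rho/R)^{2\gamma}
\]
holds for all $\rho\in[1,R/2]$, then it also holds for all $\rho\in[\frac12,1]$.
\end{theorem}

\begin{proof}
Consider a sequence of counterexamples with $R\to+\infty$, and let $\eps=R^{-\gamma}$. For $1\le2^j\le R/2$ choose $\ell_j$ with $|\ell_j(0)|\le2^{j-1}$ and $\Theta(2^j,\ell_j)\le2\eps^22^{2j\gamma}$. Lemma~\ref{lem:change}(iii) gives
\[
\sup_{B_{2^j}}|\ell_{j+1}-\ell_j|\le C\eps2^{j(1+\gamma)}.
\]
Summing, we get $\sup_{B_{2^j}}|\ell_j-\ell_0|\le C\eps2^{j(1+\gamma)}$. By Lemma~\ref{lem:change}(ii),
\begin{equation}\label{eq:fixed}
\Theta(\rho,\ell_0)\le C\eps^2\rho^{2\gamma}\qquad\text{for }1\le\rho\le R/4.
\end{equation}
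Choose coordinates in which $\ell_0=x_n$, moving the origin by at most~$1$. In these coordinates, and with $R/8$ in place of $R$, we have a blow-up sequence. By Proposition~\ref{prop:harmonic}, along a subsequence $g/\eps$ converges in $L^2_\loc$ to an affine function~$\psi$. Let $\ell$ be the signed distance from the graph of~$\eps\psi$, positive above it. For every fixed $\rho$,
\begin{equation}\label{eq:better}
\int_{(E\triangle\{\ell>0\})\cap B_\rho}|\ell|\,dx\le\frac12\int_{B'_\rho}(g-\eps\psi)^2\,dx'+C\rho\int_{B_\rho}|b|\,dx=o(\eps^2).
\end{equation}

We return to the original coordinates. Since $\sup_{B_\rho}|\ell-\ell_0|\le C\eps\rho$ for $\rho\ge1$, Lemma~\ref{lem:change}(ii) shows that~\eqref{eq:fixed} also holds for~$\ell$. Moreover $\ell(0)\to0$, by~\eqref{eq:better} and the density estimates at the origin. So in coordinates where $\ell=x_n$ we have another blow-up sequence, and by~\eqref{eq:better} Proposition~\ref{prop:strong} applies to it. We conclude that $\Theta(1,\ell)=o(\eps^2)$. Hence $\Theta(\rho)=o(\eps^2)$ uniformly for $\rho\in[\frac12,1]$, which is a contradiction.
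\end{proof}

\section{Regularity of minimisers}\label{sec:reg}

\subsection{The \texorpdfstring{$\eps$}{epsilon}-regularity theorem}

\begin{theorem}[$\eps$-regularity]\label{thm:eps}
Let $n\ge2$, $\alpha_0\in(0,1)$ and $\gamma\in(0,\alpha_0/2)$. There are $\eps_0,\kappa,C>0$, depending only on $n,\alpha_0,\gamma$, with the following property. Let $\alpha\in[\alpha_0,1)$, let $E$ be a $\Lambda$-minimiser in $\Omega$, and let $x\in\de E$ and $B_r(x)\Subset\Omega$, with $\Lambda r^\alpha\le1$. Assume that, for some $\nu\in\mathbb S^{n-1}$,
\[
\text{either}\quad\exc(x,r,\nu)\le\eps_0
\qquad\text{or}\quad|(E\triangle(x+H_\nu))\cap B_r(x)|\le\eps_0r^n.
\]
Then, in $B_{\kappa r}(x)$ and up to a null set, $E$ is the epigraph in the direction $\nu$ of a function $g$ with $|\nabla g|\le1$ and $[\nabla g]_{C^{0,\gamma}}\le Cr^{-\gamma}$.
\end{theorem}

\begin{proof}
We may take $x=0$, $r=1$ and $\nu=e_n$. Under the second assumption, Lemma~\ref{lem:flat-exc} and~\eqref{eq:tail} give $\exc(0,1/M)\le C(M^n\eps_0+M^{-\alpha_0})$ for all $M\ge2$. So, up to reducing $\eps_0$ and $\kappa$, it is enough to consider the first assumption.

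\smallskip

\textit{Step~1: decay at all boundary points}. Let $\rho_1\le1/R_0$ be a small constant, to be fixed below. Given $\lambda>0$, take $M$ from Lemma~\ref{lem:exc-flat} and set $s:=1/(2M)$. If $\eps_0$ is small, then $E$ is $\lambda$-flat in $B_{2s}$. For $y\in\de E\cap B_s$, $\ell_0(z):=z_n-y_n$ and $\rho\in[\rho_1,1]$, we get
\[
\Theta(y,\rho s,\ell_0)\le(\rho_1s)^{-n}\eps_0+C(\lambda/\rho_1)^2\le\rho_1^{2\gamma},
\]
provided that first $\lambda$ and then $\eps_0$ are small, depending on $\rho_1$. We now apply Theorem~\ref{thm:decay} to $(E-y)/(\rho s)$, with $R=1/\rho$, successively for $\rho=\rho_1,\rho_1/2,\dots$. This gives
\[
\Theta(y,\rho s)\le\rho^{2\gamma}\qquad\text{for all }\rho\in(0,1].
\]
Let $d_j:=2^{-j}\rho_1s$. For $j\ge1$ choose $\ell_j$ with $|\ell_j(y)|\le d_j/2$ and $\Theta(y,d_j,\ell_j)\le2(2^{-j}\rho_1)^{2\gamma}$. By Lemma~\ref{lem:change}(iii) and summation, $|\nabla\ell_j-e_n|\le C\rho_1^\gamma$ for all $j$. As in Lemma~\ref{lem:change}(ii), it follows that
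\[
\exc(y,d)\le C\rho_1^{2\gamma}\qquad\text{for all }d\le\rho_1s.
\]
Here $C$ does not depend on $\rho_1$. We fix $\rho_1$ so that $\exc(y,d)<\min\{\eta,\eta_1\}$ and $|\nabla\ell_j-e_n|\le\frac1{20}$.

\smallskip

\textit{Step~2: the graph}. Apply Theorem~\ref{thm:lip} with the radius $r_1:=\rho_1s/M_1$. By Step~1 the family of balls is empty. So $E$ coincides in $B_{r_1}$ with $G_g$ up to a null set, where $\Lip(g)\le\lambda_0$ and $g(0)=0$.

Let $y=(y',g(y'))$ with $|y'|<r_1/2$, and let $d_j\le r_1/4$. The hyperplane $\{\ell_j=0\}$ is the graph of an affine function $p_j$. Over the disc of centre $y'$ and radius $d_j/8$, the graphs of both $g$ and $p_j$ lie in $B_{d_j}(y)$. By Lemma~\ref{lem:change}(i),
\[
\int_{\{|z'-y'|<d_j/8\}}|g-p_j|\,dz'\le Cd_j^{\,n+\gamma}.
\]
By Campanato's characterisation of H\"older spaces~\cite{C64}, $g$ is of class $C^{1,\gamma}$ in $B'_{r_1/4}$, with $[\nabla g]_{C^{0,\gamma}}\le C$.
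\end{proof}

\subsection{De Giorgi's Regularity Theorem}

For a $\Lambda$-minimiser $E$ in $\Omega$, let $\Reg E$ be the set of points of $\de E\cap\Omega$ near which $E$ is the epigraph of a $C^1$ function in some direction. The relatively closed set $\Sing E:=(\de E\cap\Omega)\setminus\Reg E$ is the \emph{singular set}.

\begin{theorem}[Regularity of the fractional reduced boundary]\label{thm:DG}
Let $n\ge2$ and $\alpha\in(0,1)$, and let $E$ be a $\Lambda$-minimiser in $\Omega$. For $x\in\de E\cap\Omega$, the following are equivalent:
\begin{enumerate}[\indent(i)]
\item $x\in\redb^\alpha E$;
\item some limit point of $(E-x)/r$ in $L^1_\loc(\R^n)$, as $r\to0$, is a half-space;
\item $x\in\Reg E$.
\end{enumerate}
Moreover, $\Reg E$ is a $C^{1,\gamma}$ hypersurface for every $\gamma<\alpha/2$, its inner unit normal is $\nu^\alpha_E$, and $(E-x)/r\to H_{\nu^\alpha_E(x)}$ at each of its points. If $E$ has locally finite perimeter in $\Omega$, then $\Haus{n-1}(\Sing E)=0$.
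\end{theorem}

\begin{proof}
We take $\alpha_0=\alpha$. Assume (i) and let $\nu=\nu^\alpha_E(x)$. By Theorem~\ref{thm:density}(i),
\begin{equation}\label{eq:ratio}
\exc(x,r,\nu)=r^{\alpha-n}|D^\alpha\chi_E|(B_r(x))\Big(1-\nu\cdot\frac{D^\alpha\chi_E(B_r(x))}{|D^\alpha\chi_E|(B_r(x))}\Big)\to0.
\end{equation}
Assume instead (ii). By the density estimates, the boundary of the half-space contains the origin. In both cases Theorem~\ref{thm:eps} applies at some small radius, and gives (iii) together with the $C^{1,\gamma}$ regularity.

Now assume (iii), and let $\nu$ be the inner normal at $x$. Then $(E-x)/r\to H_\nu$, so (ii) holds. By Lemma~\ref{lem:flat-exc} and~\eqref{eq:tail}, $\exc(x,r,\nu)\to0$. By lower semicontinuity,
\[
\liminf_{r\to0}r^{\alpha-n}|D^\alpha\chi_E|(B_r(x))\ge|D^\alpha\chi_{H_\nu}|(B_1)>0.
\]
The identity in~\eqref{eq:ratio} then gives (i), with $\nu^\alpha_E(x)=\nu$.

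Finally, the density estimates show that $\de E\cap\Omega$ is contained in the essential boundary of~$E$. If $E$ has locally finite perimeter, then (ii) holds at $\Haus{n-1}$-a.e.\ point of this set, by the theorems of De Giorgi and Federer~\cite[Theorems~15.5 and~16.2]{M12}.
\end{proof}

\subsection{The singular set for \texorpdfstring{$\alpha$}{alpha} close to \texorpdfstring{$1$}{1}}

\begin{proposition}[Limit as $\alpha\to1^-$]\label{prop:limit}
If $\bar\alpha=1$ in Corollary~\ref{cor:compact}, then $E$ minimises the classical perimeter $P$ in $\R^n$ under compact perturbations.
\end{proposition}

\begin{proof}
Let $F$ have locally finite perimeter, with $E\triangle F\Subset B_\rho$ and $P(F;\de B_\rho)=0$. Let $\sigma\in(0,1)$. We average~\eqref{eq:comp} over the balls $B_s$ with $s\in(\rho,\rho+\sigma)$, and we get
\[
|D^{\alpha_k}\chi_{E_k}|(B_\rho)\le|D^{\alpha_k}\chi_F|(B_{\rho+\sigma})+\int_{E_k\triangle F}u_k\,dy+R_k^{-\alpha_k}|B_{\rho+1}|,
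\]
where $u_k$ is the average of $\D\chi_{B_s}$. By~\eqref{eq:ball}, $u_k\le C_{\rho,\sigma}(1+|y|)^{-n-\alpha_0}$, and $u_k\to0$ uniformly on $E\triangle F$. Since $E_k\to E$, the integral tends to zero.

For $f\in BV(\R^n)$ we have $|D^\alpha f|\rightharpoonup|Df|$ as $\alpha\to1^-$, see~\cite{CS23}. We apply this to $F\cap B_{\rho+2}$. The rest of $F$ contributes at most $C_\rho\,\mu_{n,\alpha_k}\to0$ to the variation in $B_{\rho+1}$. By lower semicontinuity we obtain $P(E;B_\rho)\le P(F;\overline{B_{\rho+\sigma}})$. Now let $\sigma\to0$.
\end{proof}

We recall the classical facts that we need, see~\cite{G84} or~\cite[Chapters~26 and~28]{M12}. Let $E$ minimise $P$ in $\R^n$ under compact perturbations. If $n\le7$, then $E$ is $\varnothing$, $\R^n$ or a half-space. If $n\ge8$, then $\de E$ is smooth outside a closed set which is $\Haus d$-negligible for every $d>n-8$.

\begin{theorem}[Singular set and Bernstein theorem]\label{thm:sing}\
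\begin{enumerate}[\indent(i)]
\item Let $2\le n\le7$. There is $\alpha_1=\alpha_1(n)<1$ such that, for $\alpha\in[\alpha_1,1)$, every $\Lambda$-minimiser $E$ has $\Sing E=\varnothing$, and every minimiser in $\R^n$ is $\varnothing$, $\R^n$ or a half-space.
\item Let $n\ge8$ and $d>n-8$. There is $\alpha_1=\alpha_1(n,d)<1$ such that, for $\alpha\in[\alpha_1,1)$, every $\Lambda$-minimiser $E$ has $\Haus d(\Sing E)=0$.
\end{enumerate}
\end{theorem}

\begin{proof}
Let $\eps_0$ and $\kappa$ be the constants of Theorem~\ref{thm:eps} for $\alpha_0=\frac12$ and $\gamma=\frac15$.

\smallskip

\textit{Proof of~(i)}. There are $\alpha_1<1$ and $R_1\ge2$ such that, if $\alpha\ge\alpha_1$, $E\in\A_\alpha(B_{R_1})$ and $0\in\de E$, then $|(E\triangle H_\nu)\cap B_1|\le\eps_0$ for some~$\nu$. Otherwise, Corollary~\ref{cor:compact} and Proposition~\ref{prop:limit} would produce a perimeter minimiser in $\R^n$ which has $0$ on its boundary and is not a half-space.

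By scaling, Theorem~\ref{thm:eps} applies at every point $x\in\de E\cap\Omega$ for all small~$r$. So $\Sing E=\varnothing$. If $E$ is a minimiser in $\R^n$, the theorem applies for \emph{all} $r>0$. Then $\de E\cap B_{\kappa r}(x)$ is a single graph whose gradient has $C^{0,\gamma}$ seminorm at most $Cr^{-\gamma}$. Letting $r\to+\infty$, we see that $E$ is a half-space.

\smallskip

\textit{Proof of~(ii)}. We use a covering argument of Federer type. We claim that there are $\alpha_1<1$ and $R_1\ge2$ with the following property. If $\alpha\ge\alpha_1$ and $E\in\A_\alpha(B_{R_1})$, then $\Sing E\cap\overline{B_1}$ is covered by finitely many balls $B_{r_i}(x_i)$ with
\begin{equation}\label{eq:cover}
x_i\in\overline{B_1},\qquad r_i\le\frac12,\qquad\sum_ir_i^d\le\frac12.
\end{equation}
If not, a sequence of counterexamples $E_k$, with $\alpha_k\to1$ and $R_k\to+\infty$, converges to a perimeter minimiser $E$. The singular points of $E$ in $\overline{B_1}$ form a compact $\Haus d$-negligible set, so they have an open cover as in~\eqref{eq:cover}.

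Suppose that points $y_k\in\Sing E_k\cap\overline{B_1}$ converge to $y$ along a subsequence. Then $y\in\de E$. If $y$ were a regular point of $E$, we would have $|(E\triangle(y+H_\nu))\cap B_r(y)|<\eps_0r^n$ for some $r$ and~$\nu$. The same inequality would hold for $E_k$ at $y_k$ for large $k$, against Theorem~\ref{thm:eps}. Hence the same balls cover $\Sing E_k\cap\overline{B_1}$ for large $k$. This contradiction proves the claim.

Since $B_{R_1r_i}(x_i)\subset B_{R_1}$, the claim can be applied again in each ball of the cover, after rescaling. After $j$ steps we obtain a cover of $\Sing E\cap\overline{B_1}$ with $\sum_ir_i^d\le2^{-j}$. Thus $\Haus d(\Sing E\cap\overline{B_1})=0$. Every $\Lambda$-minimiser in $\Omega$ belongs to $\A_\alpha(B)$ for all small balls $B\Subset\Omega$, and the conclusion follows by scaling.
\end{proof}

\begin{thebibliography}{99}

\bibitem{ADJS22} H. Antil, H. D\'iaz, T. Jing and A. Schikorra, \emph{Nonlocal bounded variations with applications}, arXiv:2208.11746.

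\bibitem{CRS10} L. Caffarelli, J.-M. Roquejoffre and O. Savin, \emph{Nonlocal minimal surfaces}, Comm. Pure Appl. Math. \textbf{63} (2010), 1111--1144.

\bibitem{CaS07} L. Caffarelli and L. Silvestre, \emph{An extension problem related to the fractional Laplacian}, Comm. Partial Differential Equations \textbf{32} (2007), 1245--1260.

\bibitem{CV11} L. Caffarelli and E. Valdinoci, \emph{Uniform estimates and limiting arguments for nonlocal minimal surfaces}, Calc. Var. Partial Differential Equations \textbf{41} (2011), 203--240.

\bibitem{CV13} L. Caffarelli and E. Valdinoci, \emph{Regularity properties of nonlocal minimal surfaces via limiting arguments}, Adv. Math. \textbf{248} (2013), 843--871.

\bibitem{C64} S. Campanato, \emph{Propriet\`a di una famiglia di spazi funzionali}, Ann. Scuola Norm. Sup. Pisa (3) \textbf{18} (1964), 137--160.

\bibitem{CG10} M. C. Caputo and N. Guillen, \emph{Regularity for non-local almost minimal boundaries and applications}, arXiv:1003.2470.

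\bibitem{CS19} G. E. Comi and G. Stefani, \emph{A distributional approach to fractional Sobolev spaces and fractional variation: existence of blow-up}, J. Funct. Anal. \textbf{277} (2019), 3373--3435; arXiv:1809.08575.

\bibitem{CS23} G. E. Comi and G. Stefani, \emph{A distributional approach to fractional Sobolev spaces and fractional variation: asymptotics I}, Rev. Mat. Complut. \textbf{36} (2023), 491--569; arXiv:1910.13419.

\bibitem{CS24} G. E. Comi and G. Stefani, \emph{On sets with finite distributional fractional perimeter}, arXiv:2303.10989.

\bibitem{DG61} E. De Giorgi, \emph{Frontiere orientate di misura minima}, Seminario di Matematica della Scuola Normale Superiore di Pisa, 1960--61.

\bibitem{DSVV26} S. Dipierro, O. Savin, E. Valdinoci and R. Villa, \emph{Regularity theory for non-local almost minimal surfaces via Euler--Lagrange inequalities at small scales}, arXiv:2610.38940.

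\bibitem{FPSS22} V. Franceschi, A. Pinamonti, G. Saracco and G. Stefani, \emph{The Cheeger problem in abstract measure spaces}, arXiv:2207.00482.

\bibitem{G84} E. Giusti, \emph{Minimal surfaces and functions of bounded variation}, Birkh\"auser, Basel, 1984.

\bibitem{GMP22} M. Goldman, B. Merlet and M. Pegon, \emph{Uniform $C^{1,\alpha}$-regularity for almost-minimizers of some nonlocal perturbations of the perimeter}, arXiv:2209.11006.

\bibitem{M12} F. Maggi, \emph{Sets of finite perimeter and geometric variational problems}, Cambridge University Press, Cambridge, 2012.

\bibitem{SV13} O. Savin and E. Valdinoci, \emph{Regularity of nonlocal minimal cones in dimension 2}, Calc. Var. Partial Differential Equations \textbf{48} (2013), 33--39.

\bibitem{Sch22} H. Sch\"onberger, \emph{Extending linear growth functionals to functions of bounded fractional variation}, arXiv:2209.13956.

\bibitem{SS15} T.-T. Shieh and D. Spector, \emph{On a new class of fractional partial differential equations}, Adv. Calc. Var. \textbf{8} (2015), 321--336.

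\bibitem{S20} M. \v{S}ilhav\'y, \emph{Fractional vector analysis based on invariance requirements (critique of coordinate approaches)}, Contin. Mech. Thermodyn. \textbf{32} (2020), 207--228.

\end{thebibliography}

\end{document}
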